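\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{icor}[itheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\B{\mathbb{B}}\def\D{\mathbb{D}}
\DeclareMathOperator{\cov}{covol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\U}{U}

\title{The exceptional locus of Picard modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a Picard modular variety of level at least $3$, of any dimension, all entire curves and all positive-dimensional subvarieties not of general type lie in the boundary or in finitely many sub-ball quotients of dimension at most $22$. The proof replaces horoball neighborhoods by a Green function built from all the special divisors, whose curvature is computed by Poisson summation. The same function treats groups with torsion and orthogonal groups, and gives a criterion for hyperbolicity modulo special divisors that does not depend on the dimension. As applications, we bound the dimension of simple abelian varieties of Picard type with level structure over $\C(t)$, and the Brauer groups and N\'eron--Severi discriminants of K3 surfaces over $\C(t)$.
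\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a hermitian space of signature $(n,1)$ over an imaginary quadratic field $K$. The quotient $X=\Gamma\backslash\B^n$ of the ball by an arithmetic group $\Gamma\subset\U(V)$ is a Picard modular variety. For $n\ge2$ these account, up to commensurability, for all arithmetic complex hyperbolic manifolds with cusps. If $\Gamma$ is neat, $X$ has a smooth toroidal compactification $\bar X$ with boundary $D$. Each $K$-subspace of signature $(m,1)$ defines an $m$-dimensional sub-ball quotient of $\bar X$, called a special divisor when $m=n-1$.

Bakker and Tsimerman \cite{BT} proved that $K_{\bar X}$ is ample for $n\geq6$, and asked whether $\bar X$ satisfies the Green--Griffiths conjecture. When the cusps are deep enough, all entire curves and all subvarieties not of general type lie in $D$ \cite{Na,BT,Br,Me}. At small level this fails: Memariansorkhabi and Yeung \cite{MY} find rational curves meeting the interior at level $3$ in every dimension. Their curves are modular curves. Our first result says that all such exceptions come from sub-ball quotients of bounded dimension. We say that $\Gamma$ has \emph{level} $\ell$ if it acts trivially on $\Lambda/\ell\Lambda$ for some lattice $\Lambda\subset V$. For $\ell\geq 3$ such a group is neat.

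\begin{itheorem}\label{A}
Let $X=\Gamma\backslash\B^n$ be a Picard modular variety.
\begin{enumerate}
\item If $\Gamma$ has level $\ell\ge3$, there is a finite union $S$ of sub-ball quotients of dimension at most $22$ such that $D\cup S$ contains every nonconstant entire curve in $\bar X$ and every positive-dimensional subvariety not of general type.
\item If $\Gamma$ is any neat group, there is a finite union $S$ of sub-ball quotients of dimension at most $108$ such that $D\cup S$ contains every subvariety of dimension at least $4$ that is not of general type.
\end{enumerate}
\end{itheorem}

In particular, at level $\ell\geq3$ and for $n\ge23$, the conjectures of Green--Griffiths and Lang hold for $\bar X$, and the exceptional locus is controlled by Shimura subvarieties whose dimension does not grow with $n$. Part (2) should be compared with Cadorel's theorem \cite{Ca} that subvarieties of dimension at least $6$ not contained in $D$ are of general type.

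The method also bounds the dimension of certain abelian varieties.

\begin{icor}\label{B}
Let $k$ be the function field of a complex curve of genus at most $1$. Let $\mathcal A/k$ be a non-isotrivial, geometrically simple abelian variety of dimension $g$ with an action of $\mathcal O_K$ of signature $(g-1,1)$, and with a polarization whose Rosati involution is conjugation on $K$.
\begin{enumerate}
\item If all points of $\mathcal A[\ell]$ are $k$-rational for some $\ell\ge3$, then $g\le23$.
\item If $\mathcal A$ is semistable, the polarization is principal, and $K=\Q(\sqrt{-\delta})$ with $\delta\ge7$ squarefree, then $g\le59$.
\end{enumerate}
\end{icor}

Both statements come from a slope inequality. Let $d=\dim_\Q V$. We say that $\Gamma$ has \emph{root level} $\tau$ if there are lattices $\Lambda\subset\Lambda'$ in $V$ with
\[
[\Lambda':\Lambda]=\tau^d\qquad\text{and}\qquad(\gamma-1)\Lambda'\subset\Lambda\quad\text{for all }\gamma\in\Gamma .
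\]
Every $\Gamma$ has root level $1$, and a group of level $\ell$ has root level $\ell$. The kernel of the action on the discriminant group of an integral lattice has root level equal to the root discriminant. Put
\[
\sigma_n=\frac{n(n+1)}{2\pi(2n+1)\,\bigl(n\cdot(n+1)!\bigr)^{1/(n+1)}},\qquad\text{so that}\quad\lim_{n\to\infty}\sigma_n=\frac e{4\pi}.
\]

\begin{itheorem}\label{C}
Let $\Gamma$ be neat of root level $\tau$, and let $0<\lambda<(n+1)\sigma_n\tau$. There is a finite union $S$ of special divisors such that $K_{\bar X}+(1-\lambda)D$ is big on every subvariety not contained in $D\cup S$.
\end{itheorem}

By \cite{BT}, this divisor is ample for $0<\lambda<\frac{n+1}{2\pi}$. That proof uses disjoint horoball neighborhoods of the cusps, and its range is limited by the modular curves in $\bar X$. By allowing poles along special divisors we can let the horoballs overlap. The slope then grows with the root level, even if the group fixes only a small part of the torsion and some of the cusps remain shallow.

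The same construction sees elliptic points, and it works for orthogonal groups. Root level is defined for these groups in the same way.

\begin{itheorem}\label{D}
Let $X$ be the quotient of a ball or of a type IV domain by an arithmetic subgroup, possibly with torsion, of $\U(V)$ as above or of a rational orthogonal group of signature $(n,2)$, $n\geq1$. Suppose that this subgroup has root level $\tau>8\pi$. There is a finite union $S$ of special divisors in the Baily--Borel compactification $X^*$ with the following property. Every positive-dimensional subvariety of $X^*$ that meets $X$ and is not contained in $S$ is of general type, and has no Zariski dense entire curve.
\end{itheorem}

Earlier results with torsion, such as \cite{GHS,Ma,HM}, prove that $X$ itself is of general type. Theorem \ref{D} covers its subvarieties and entire curves as well, with one constant for all dimensions. It also gives explicit function field forms of the conjectures of Shafarevich and V\'arilly-Alvarado on K3 surfaces (see \cite{VA}; for the analogous torsion problem see \cite{LY}).

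\begin{icor}\label{E}
Let $k$ be as in Corollary \ref{B}, and let $\mathcal S/k$ be a non-isotrivial K3 surface of geometric Picard number $\rho$. Then
\[
\#\Br(\mathcal S_{\bar k})^{\operatorname{Gal}(\bar k/k)}\le(8\pi)^{22-\rho}.
\]
If the Galois action on $\NS(\mathcal S_{\bar k})$ is trivial, the same bound holds for $|\operatorname{disc}\NS(\mathcal S_{\bar k})|$.
\end{icor}

One would like Theorem \ref{A}(1) for every neat group. We do not prove this: it would require a slope above $1/2$ at root level $1$, and $e/4\pi<1/2$. Arithmeticity is used throughout.

Several ingredients are borrowed. For a Gaussian test function, the terms of our Green function are Kudla's \cite{Ku}, and their curvature forms are those of Kudla--Millson \cite{KM}. The cancellation we use is then the modularity of the Kudla--Millson theta series at the point $i$. For the relation with Borcherds lifts see \cite{ES}. Borcherds products were used to constrain families of K3 surfaces in \cite{BKPS}. The idea of optimizing over radial functions with sign conditions on both sides of the Poisson formula comes from sphere packing \cite{CE}. The passage from slopes to entire curves is Nadel's argument \cite{Na}.

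\subsection*{Outline}
Section \ref{background} fixes notation and recalls the Hodge theory we need. Section \ref{green} constructs the Green function. Section \ref{bound} bounds its multiplicity along a divisor in terms of the local monodromy. The theorems are deduced in Section \ref{apps}.

\section{Background}\label{background}

Let $V$ be a $\Q$-vector space of dimension $d\geq3$ with a symmetric bilinear form $(\,,)$ of signature $(d-2,2)$. Let $\D$ be a connected component of
\[
\{[Z]\in\mathbb P(V_\C):(Z,Z)=0,\ (Z,\bar Z)<0\}.
\]
The tautological bundle $L$ has the metric $\|Z\|^2=-(Z,\bar Z)$. Its curvature is $\omega=-dd^c\log\|Z\|^2$, where $dd^c=\frac i{2\pi}\partial\bar\partial$. For a hermitian space $(V,h)$ we take $(\,,)=\operatorname{Re}h$, so $d=2n+2$. The ball is then the intersection of $\D$ with an eigenspace of $K$, and $K_{\bar X}+D=(n+1)L$ for neat $\Gamma$ \cite{Mu}.

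A point $x=[Z]$ determines a negative plane in $V_\R$. Write $v_-$ for the projection of $v$ to this plane, and set $\iota_xv=v-2v_-$. Put
\[
R_x(v)=-(v_-,v_-)=\frac{2|(v,Z)|^2}{\|Z\|^2},\qquad |v|_x^2=(v,\iota_xv)=(v,v)+2R_x(v).
\]
Thus $|\cdot|_x$ is a Euclidean norm. A rational vector $v$ with $(v,v)>0$ defines the special divisor $R_x(v)=0$.

From now on a \emph{lattice} is a real multiple of a full lattice in $V$. Duals $P^\vee$ and complements $M^\perp$ are taken for $(\,,)$. The covolume of a lattice $P$ for $|\cdot|_x$ does not depend on $x$, and the Euclidean dual of $P$ is $\iota_xP^\vee$. Hence, if $P$ has covolume $1$ and $M$ is a rational subspace,
\begin{equation}\label{dual}
\cov_x(P\cap M)=\cov_x(P^\vee\cap M^\perp).
\end{equation}

\begin{definition}
A \emph{variation} consists of a smooth projective variety $Y$ of dimension $m\geq1$, a simple normal crossing divisor $E=\sum E_i$, and a generically immersive holomorphic map $f$ from the universal cover of $Y^\circ=Y\smallsetminus E$ to $\D$, equivariant for a representation of $\pi_1(Y^\circ)$ in an arithmetic group $\Gamma$. Let $\gamma_i$ be the monodromy around $E_i$, of order $\mu_i\le\infty$, and put
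\[
\Delta=\sum_i(1-1/\mu_i)E_i,\qquad V_0=\{v\in V_\R:R_{f(\cdot)}(v)\equiv0\}.
\]
\end{definition}

A variation is a polarized integral variation of Hodge structure with $h^{2,0}=1$. We use three standard facts about it.

\smallskip
(V1) The map $Y^\circ\to\Gamma\backslash\D$ extends to a morphism from $Y$ to the Baily--Borel compactification \cite{Bo}. Thus $L$ extends to a big $\Q$-line bundle on $Y$. Let $q_i$ be local equations of the $E_i$, and let $\psi_L$ be a local weight of the metric, so that $dd^c\psi_L=\omega$ on $Y^\circ$. Then $\psi_L$ is bounded above, and $e^{-\psi_L}$ grows at most polynomially in those $\log|q_i|^{-1}$ for which $\mu_i=\infty$ \cite{Mu,Sc}.

\smallskip
(V2) On an $m$-dimensional complex submanifold of $\D$ we have $dd^c\log\omega^m\ge\kappa_m\omega$ with $\kappa_m=1$. For a submanifold of a ball we may take $\kappa_m=m+1$. This follows from the Gauss equation and the curvature of the two domains.

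\smallskip
(V3) Consider a disk meeting $E_i$ transversally at a general point, with coordinate $q=e^{2\pi iz}$, where $y=\operatorname{Im}z$ and $0\le\operatorname{Re}z\le1$. The monodromy is $\gamma=\gamma_s\exp N$, where $\gamma_s$ has finite order $\mu$ and commutes with $N$, and $N^3=0$. By the nilpotent orbit theorem \cite{Sc},
\[
f(z)=[\exp(zN)\Psi(w)],\qquad w=e^{2\pi iz/\mu},
\]
with $\Psi$ holomorphic at $0$. The vector $Z_0=\Psi(0)$ is an eigenvector of $\gamma_s$. The point $x_0(z)=[\exp(zN)Z_0]$ lies in $\D$ for large $y$, and its distance from $f(z)$ tends to $0$. The function $p(y)=\|\exp(zN)Z_0\|^2$ is a polynomial of degree at most $j$, where $j=1$ if $N^2=0$ and $j=2$ otherwise. If $N\ne0$, then
\[
Nv=(v,a)b-(v,b)a,
\]
where $a,b$ span a plane on which the form is negative semidefinite. These are the degenerations of types II and III.

\smallskip
The space $V_0$ is positive definite and monodromy invariant. It need not be rational, but lattice vectors cannot be too close to it.

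\begin{lemma}\label{liouville}
Let $P$ be a lattice, and fix a norm on $V_\R$. There is $C>0$ such that $\operatorname{dist}(v,V_0)\ge C^{-1}|v|^{-C}$ for all $v\in P\smallsetminus V_0$.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.13]{De}, the variation $V_\C$ is a direct sum $\bigoplus\mathbb S_t\otimes H_t$. Here the $\mathbb S_t$ are pairwise non-isomorphic irreducible local systems, each with a polarized complex variation of Hodge structure unique up to shift, and the $H_t$ are constant Hodge structures. The line $L$ lies in one summand, say for $t=1$. If $\mathbb S_1$ were unitary it would have a single Hodge type, and $L$ would be flat. So $\mathbb S_1$ is not unitary.

The sum $V_u$ of the unitary isotypic components is therefore orthogonal to $L$. It is stable under conjugation, so $V_u\subset V_0\otimes\C$. The reverse inclusion holds because $V_0$ is definite and invariant. Isotypic components of a rational representation are defined over $\bar\Q$. Hence $V_0$ is cut out by linear forms with algebraic coefficients, and the lemma is Liouville's inequality.
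\end{proof}

\section{A Green function}\label{green}

Fix a radial Schwartz function $\phi\neq0$ on $\R^d$ with $\phi\ge0$ and $\hat\phi\ge0$. Write $\phi(v)=F(|v|^2)$ and $\hat\phi(v)=F^*(|v|^2)$, and put
\begin{equation}\label{Ir}
I_r=\int_{\R^r}\phi=\int_{\R^{d-r}}\hat\phi,
\end{equation}
where the integrals are over linear subspaces. Define
\[
\xi_F(v,x)=\int_1^\infty F\bigl((v,v)+2uR_x(v)\bigr)\frac{du}u\ \ge0 .
\]
Now fix a variation and a monodromy invariant lattice $P$ of covolume $1$. Set
\begin{align*}
G_P&=\sum_{v\in P\smallsetminus V_0}\xi_F(v,f)+\sum_{v\in P^\vee\smallsetminus V_0}\xi_{F^*}(v,f),\\
c_P&=\sum_{v\in P\cap V_0}F((v,v))+\sum_{v\in P^\vee\cap V_0}F^*((v,v)).
\end{align*}
Then $G_P$ is a function on $Y^\circ$ with values in $[0,\infty]$.

\begin{prop}\label{psh}
The function $c_P\psi_L-G_P$ is plurisubharmonic on $Y^\circ$, and is not identically $-\infty$.
\end{prop}

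\begin{proof}
Write $R=R_x(v)$. We have $\xi_F(v,x)=\int_R^\infty F((v,v)+2s)\,ds/s$. Since $F$ decays rapidly, for every $t$
\[
\xi_F(v,x)\le C_t(1+|v|_x)^{-t}\bigl(1+\log^+(1/R)\bigr).
\]
The holomorphic functions $(v,Z)$, for $v$ in the unit sphere of $V_\R/V_0$, form a compact family, and none vanishes identically. So the integral of $\log^+(1/R)$ over a small ball in $Y^\circ$ is $O(1+\log^+\operatorname{dist}(v,V_0)^{-1})$. By Lemma \ref{liouville}, the series $G_P$ converges in $L^1_{\rm loc}$.

For $v\notin V_0$ we have $dd^c\log R=\omega+[\operatorname{div}(v,Z)]$. The divisor is empty unless $(v,v)>0$. Differentiating $\xi_F$ as a function of $\log R$ gives
\begin{equation}\label{ddc}
dd^c\xi_F(v)=\Omega_F(v)-F((v,v))\,[\operatorname{div}(v,Z)]\le\Omega_F(v),
\end{equation}
where $\Omega_F(v)$ is the smooth form
\[
\Omega_F(v)=-F(|v|_x^2)\,\omega-2F'(|v|_x^2)\,R\,\tfrac i{2\pi}\partial\log R\wedge\bar\partial\log R .
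\]
This last formula makes sense on $\D$ for every $v\in V_\R$.

Normalize $\|Z\|=1$ at $x$. A tangent vector at $x$ is represented by $Z'=a+ib$, with $a,b$ real and orthogonal to the negative plane. Up to one common constant, $\omega$ takes the value $|a|^2+|b|^2$ on this vector, and $R\frac i{2\pi}\partial\log R\wedge\bar\partial\log R$ takes the value $2(v,a)^2+2(v,b)^2$. Thus $\Omega_F(v)$ takes the value
\[
-(\mathcal D_a+\mathcal D_b)\phi(v),\qquad\text{where}\quad
\mathcal D_a=(v,a)\,\partial_a+\partial_a\circ(v,a),
\]
and $\phi$ is regarded as a function on the Euclidean space $(V_\R,|\cdot|_x)$. The operator $\mathcal D_a$ anticommutes with the Fourier transform. So the Fourier transform of $\Omega_F$ in $v$ is $-\Omega_{F^*}$. This function is invariant under $\iota_x$, and Poisson summation gives
\[
\sum_{v\in P}\Omega_F(v)+\sum_{v\in P^\vee}\Omega_{F^*}(v)=0 .
\]
For $v\in V_0$, the pullback of $\Omega_F(v)$ by $f$ is $-F((v,v))\,\omega$, and likewise for $F^*$. The terms with $v\notin V_0$ therefore sum to $c_P\omega$, locally uniformly. By \eqref{ddc}, $c_P\psi_L-G_P$ is a decreasing limit of quasi-plurisubharmonic functions whose negative curvature tends to zero locally uniformly. It is therefore plurisubharmonic.
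\end{proof}

The function $G_P$ is large wherever some sublattice has small covolume.

\begin{lemma}\label{lower}
Let $M\subset V$ be a rational subspace of dimension $r$, and let $T>1$. At any point $x$ in the image of $f$,
\[
G_P\ge\frac{2I_r(1-1/T)}{\cov_x(P\cap M)}-c_P\log T .
\]
\end{lemma}

\begin{proof}
For $u\ge1$ consider the Euclidean norm $|v|_u^2=|v|_x^2+2(u-1)R_x(v)$. Discarding nonnegative terms,
\[
G_P\ge\int_1^T\Bigl(\sum_{v\in P\cap M}F(|v|_u^2)+\sum_{v\in P^\vee\cap M^\perp}F^*(|v|_u^2)-c_P\Bigr)\frac{du}u .
\]
The restrictions of $\phi$ and $\hat\phi$ to subspaces have nonnegative Fourier transforms. By Poisson summation and \eqref{Ir}, the two sums are at least $I_r/\cov_u(P\cap M)$ and $I_r/\cov_u(P^\vee\cap M^\perp)$.

Let $t_1,t_2\in[0,1]$ be the eigenvalues of the compression, to the negative plane, of the Euclidean projection onto $M$. The corresponding eigenvalues for $M^\perp$ are $1-t_1$ and $1-t_2$, because $\iota_xM^\perp$ is the Euclidean complement of $M$. By \eqref{dual},
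\[
\frac{\cov_u(P\cap M)^2\cov_u(P^\vee\cap M^\perp)^2}{\cov_x(P\cap M)^4}
=\prod_{i=1}^2\bigl(1+2(u-1)t_i\bigr)\bigl(1+2(u-1)(1-t_i)\bigr)\le u^4 .
\]
By the inequality of the means, the two sums add up to at least $2I_r/(u\cov_x(P\cap M))$. Now integrate.
\end{proof}

\section{Boundary multiplicity inequalities}\label{bound}

Fix a variation and two monodromy invariant lattices $A,B$ of covolume $1$. In practice they are the rescalings of lattices $\Lambda\subset\Lambda'$ of index $\tau^d$. The condition $(\gamma-1)\Lambda'\subset\Lambda$ then reads
\begin{equation}\label{level}
(\gamma-1)B\subset\tau A .
\end{equation}
Put $G=G_A+G_{B^\vee}$ and $c=c_A+c_{B^\vee}$. Since $G\ge0$, Proposition \ref{psh} and (V1) show that $c\psi_L-G$ extends across $E$ as a plurisubharmonic weight on $cL$. Let $\nu_i$ be its generic Lelong number along $E_i$. By Siu's decomposition \cite{Si},
\begin{equation}\label{pseff}
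cL-\sum_i\nu_iE_i\quad\text{is pseudoeffective.}
\end{equation}
The number $\nu_i$ can be computed on almost every transversal disk. So $\nu_i\ge\nu$ provided that $G\ge(\nu-o(1))\log|q|^{-2}$ on the disks of (V3).

\begin{lemma}\label{product}
Suppose that $\gamma\in\Gamma$ satisfies \eqref{level}, and let $M=\im(\gamma-1)$ have dimension $r$. For every $x\in\D$,
\[
\cov_x(A\cap M)\cov_x(B^\vee\cap M)\le\tau^{-r}\,{\det}'_x(\gamma-1),
\]
where $\det'_x$ is the product of the nonzero singular values for $|\cdot|_x$.
\end{lemma}

\begin{proof}
The map $\gamma-1$ induces an isomorphism $V/M^\perp\to M$. By \eqref{dual}, the image of $B$ in $V_\R/M_\R^\perp$ has covolume $1/\cov_x(B^\vee\cap M)$. So $(\gamma-1)B$ has covolume $\det'_x(\gamma-1)/\cov_x(B^\vee\cap M)$ in $M_\R$. It is a sublattice of $\tau(A\cap M)$.
\end{proof}

\begin{prop}\label{local}
Suppose that $\gamma=\gamma_i\ne1$ satisfies \eqref{level}. Let $r$ be the rank of $\gamma-1$, and use the notation of \textup{(V3)}.
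\begin{enumerate}
\item If $N\ne0$ and $\gamma_sZ_0=Z_0$, then
\[\nu_i\ge\frac{I_r\,\tau}{j\pi}\Bigl(\frac\tau2\Bigr)^{(r-2)/2}.\]
\item In all other cases, if $\phi(v)=e^{-\pi|v|^2}$, then
\[\nu_i\ge2\Bigl(\frac\tau8\Bigr)^{r/2}-\frac{c-2}\mu .\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $M=\im(\gamma-1)$. We will use that $N$ vanishes on every definite $N$-invariant subspace, since it is skew and nilpotent.

(1) The subspace $M_0=\im(\gamma_s-1)$ is orthogonal to $x_0=x_0(z)$, hence positive definite. So $M=M_0\oplus\im N$, and $\dim M_0=r-2$. The decomposition $V=M_0\oplus M_0^\perp$ is orthogonal for $|\cdot|_{x_0}$. On $M_0$, the map $\gamma$ is an isometry. On $M_0^\perp$, we have $\gamma-1=(1+N/2)N$, and $1+N/2$ has determinant $1$ on $\im N$. Both nonzero singular values of $N$ equal the area $|a\wedge b|_{x_0}$. Hence
\[
{\det}'_{x_0}(\gamma-1)\le2^{r-2}\,|a\wedge b|_{x_0}^2 .
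\]
On $\im N$ we have $|v|_{x_0}^2\le2|v_-|_{x_0}^2$, so $|a\wedge b|_{x_0}\le2|a_-\wedge b_-|_{x_0}$. Put $Z=\exp(zN)Z_0$. Then $p'=-2i(NZ,\bar Z)$. Writing $Z=\sqrt{p/2}\,(e_1+ie_2)$ in an orthonormal basis of the negative plane gives $|p'|=2p\,|a_-\wedge b_-|_{x_0}$. Therefore
\[
|a\wedge b|_{x_0}\le|p'/p|\le(1+o(1))\,j/y .
\]

Apply Lemma \ref{product} at $x_0(z)$. The norms at $x_0(z)$ and $f(z)$ agree up to a factor $1+o(1)$. Lemma \ref{lower}, applied to $A$ and $B^\vee$, and the inequality of the means now give
\[
G\ge(1-o(1))\,4I_r\Bigl(1-\frac1T\Bigr)\,\tau\Bigl(\frac\tau2\Bigr)^{(r-2)/2}\frac yj-c\log T .
\]
Divide by $\log|q|^{-2}=4\pi y$. Let $y\to\infty$, and then $T\to\infty$.

(2) If $\gamma_sZ_0=Z_0$, then $N=0$; put $W=M$. If $\gamma_sZ_0\ne Z_0$, put $W=\ker(\gamma_s-1)$. In both cases $W$ is orthogonal to $x_0(z)$. So it is positive definite and is killed by $N$. In the second case it follows that $W=M^\perp$. In both cases $V=M\oplus M^\perp$, and the decomposition is orthogonal for $|\cdot|_{x_0}$. Hence $\det'_{x_0}(\gamma-1)$ equals $\delta_\gamma=|\det(\gamma-1|_M)|$.

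Let $(P_1,P_2)=(A,B^\vee)$ if $W=M$, and $(P_1,P_2)=(A^\vee,B)$ if $W=M^\perp$. By Poisson summation, \eqref{dual} and Lemma \ref{product},
\begin{equation}\label{theta}
\sum_{t=1}^2\ \sum_{v\in P_t\cap W}e^{-\pi(v,v)}\ge\sum_{t=1}^2\frac1{\cov(P_t\cap W)}\ge2\tau^{r/2}\delta_\gamma^{-1/2}.
\end{equation}
The vectors in $V_0$ contribute at most $c-2$ to the left side, because each of the other two lattices contributes at least $1$ to $c$.

For $v\in W$ we have $(v,\exp(zN)\Psi(w))=(v,\Psi(w))=O(|w|)$, while $\|\exp(zN)\Psi(w)\|$ is bounded below. Thus $R_{f(z)}(v)=O(|q|^{2/\mu})$, and
\[
\xi_F(v,f(z))\ge\mu^{-1}e^{-\pi(v,v)}\log|q|^{-2}-O(1).
\]
Summing over finite sets of vectors outside $V_0$ gives
\[
\nu_i\ge\mu^{-1}\bigl(2\tau^{r/2}\delta_\gamma^{-1/2}-(c-2)\bigr).
\]

It remains to check that $\mu\,\delta_\gamma^{1/2}\le8^{r/2}$. The characteristic polynomial of $\gamma|_M$ is a product of cyclotomic polynomials $\Phi_t$ with $t\ge2$, and $\mu$ divides the product of the indices $t$. So it suffices to show that $t\,\Phi_t(1)^{1/2}\le8^{\varphi(t)/2}$. This is clear for $t=6$. For $t\neq 6$ it follows from $\Phi_t(1)\le t\le2^{\varphi(t)}$.
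\end{proof}

Call the variation \emph{$Q$-generic} if $V_0$ contains no nonzero vector $v$ of $A$, $A^\vee$, $B$ or $B^\vee$ with $(v,v)\le Q$. In that case the four lattices meet $V_0$ in $\sqrt Q$-separated sets. So for every $\epsilon>0$ there is $Q=Q(\phi,\epsilon)$ such that $Q$-generic variations satisfy
\begin{equation}\label{csmall}
c\le2\bigl(\phi(0)+\hat\phi(0)\bigr)+\epsilon .
\end{equation}

\begin{prop}\label{slope}
\leavevmode
\begin{enumerate}
\item Let $d=2n+2$ and $0<\lambda<\sigma_n$. There is $Q=Q(n,\lambda)$ with the following property. If the variation is $Q$-generic, and $(\gamma_i-1)^2=0$ and $(\gamma_i-1)B\subset\tau_iA$ for all $i$, then $L-\lambda\sum_{\gamma_i\ne1}\tau_iE_i$ is pseudoeffective.
\item Let $\tau>8\pi$. There are $Q=Q(d,\tau)$ and $\lambda>1$ with the following property. If the variation is $Q$-generic and every $\gamma_i$ satisfies \eqref{level}, then $L-\lambda\Delta$ is pseudoeffective.
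\end{enumerate}
\end{prop}

\begin{proof}
(1) Proposition \ref{local}(1) applies with $r=2$ and $j=1$, so $\nu_i\ge I_2\tau_i/\pi$ whenever $\gamma_i\neq1$. By \eqref{pseff} and \eqref{csmall}, it suffices to find $\phi$ with
\begin{equation}\label{ratio}
\frac{I_2}{2\pi(\phi(0)+\hat\phi(0))}>\lambda .
\end{equation}
Let $\beta$ be the indicator function of the ball of volume $n$ centered at $0$ in $\R^{2n+2}$. Its radius $\varrho$ satisfies $\pi\varrho^2=(n\cdot(n+1)!)^{1/(n+1)}$. For $\phi=\hat\beta^2$ we have $\hat\phi=\beta*\beta\ge0$, $\phi(0)=n^2$ and $\hat\phi(0)=n$. The restriction of $\hat\beta$ to a plane is the Fourier transform of the marginal
\[
\frac{n(n+1)}{\pi\varrho^2}\Bigl(1-\frac{|v|^2}{\varrho^2}\Bigr)_+^n,\qquad v\in\R^2 .
\]
By Plancherel, $I_2=n^2(n+1)^2/((2n+1)\pi\varrho^2)$. So the left side of \eqref{ratio} equals $\sigma_n$. Finally, approximate $\beta$ from below by smooth nonnegative radial functions. Then $\phi$ is a Schwartz function, and $\phi(0)$, $\hat\phi(0)$ and $I_2$ converge to the values above.

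(2) Take $\phi(v)=e^{-\pi|v|^2}$, so that $I_r=1$. Choose $Q$ so that $c\le4+\epsilon$, where $0<\epsilon<\min(0.08,\,\tau/2\pi-4)$. In case (1) of Proposition \ref{local},
\[
\nu_i\ge\tau/2\pi>4+\epsilon .
\]
In case (2) we have $\mu\ge2$. If $r\ge2$, then $\nu_i\ge2\pi-1.04>5$. If $r=1$, then $\gamma_i$ is a reflection, so $\mu_i=2$ and $\nu_i\ge2\sqrt\pi-1.04>5/2$. In every case $\nu_i\ge\lambda c(1-1/\mu_i)$ for a fixed $\lambda>1$, and we conclude by \eqref{pseff}.
\end{proof}

\section{Hyperbolicity and applications}\label{apps}

The following is the orbifold form of a standard criterion; compare \cite{Na,Br,Ca}.

\begin{prop}\label{criterion}
Let $(Y,E,f)$ be a variation of dimension $m$, and suppose that $L-\lambda\Delta$ is pseudoeffective.
\begin{enumerate}
\item If $\lambda\kappa_m>1$, then $Y$ is of general type.
\item If $\lambda\kappa_1>1$, then no entire curve is Zariski dense in $Y$.
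\end{enumerate}
\end{prop}

\begin{proof}
(1) In local coordinates let $e^u$ be the density of $\omega^m$. By (V2), the weight
\[
u-\kappa_m\psi_L+\sum_i(1-1/\mu_i)\log|q_i|^2
\]
on $K_Y+\Delta-\kappa_mL$ is plurisubharmonic on $Y^\circ$. Near a general point of $E_i$ we have $e^u=O(|q_i|^{2/\mu_i-2})$. For finite $\mu_i$ this holds because $f$ is holomorphic in $q_i^{1/\mu_i}$. For $\mu_i=\infty$ it is the Schwarz lemma. By (V1), the weight is at most $O(\log\log|q_i|^{-1})$ there. So it extends across the general point of each $E_i$, and then across codimension two. Thus $K_Y+\Delta-\kappa_mL$ is pseudoeffective, and
\[
K_Y=(K_Y+\Delta-\kappa_mL)+\lambda^{-1}(L-\lambda\Delta)+(\kappa_m-\lambda^{-1})L
\]
is big.

(2) Choose rational numbers $\lambda'$ and $t$ with $1/\lambda<1/\lambda'<t<\kappa_1$. The divisor $L-\lambda'\Delta$ is big. So for some $l$ there is a nonzero section $s$ of $lL$ vanishing on $l\lambda'\Delta$. Its norm is bounded, by (V1). Suppose that $\alpha:\C\to Y$ is Zariski dense, and put
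\[
\eta=\|s\circ\alpha\|^{2t/l}\,\alpha^*\omega\not\equiv0 .
\]
Away from $\alpha^{-1}(E)$ we have $dd^c\log\eta\ge(\kappa_1-t)\,\alpha^*\omega\ge\epsilon\eta$ for some $\epsilon>0$.

We claim that $\eta$ is bounded near each point of $\alpha^{-1}(E)$. Let $\zeta$ be a coordinate centered there, and let $n_i\geq1$ be the orders of contact with the components $E_i$ through the image point. If one of the $\mu_i$ is infinite, then $\alpha^*\omega=O(|\zeta|^{-2})$ by the Schwarz lemma, and $\|s\|^{2t/l}=O(|\zeta|^2)$ because $t\lambda'>1$. Otherwise $f$ is holomorphic in the $q_i^{1/\mu_i}$, so
\[
\alpha^*\omega=O\Bigl(1+\sum_i|\zeta|^{2n_i/\mu_i-2}\Bigr),\qquad
\|s\|^{2t/l}=O\Bigl(\prod_i|\zeta|^{2n_i(1-1/\mu_i)}\Bigr).
\]
The product is again bounded, which proves the claim. Hence $dd^c\log\eta\ge\epsilon\eta$ on all of $\C$. This contradicts the Ahlfors--Schwarz lemma \cite[Lemma 3.2]{Dem}.
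\end{proof}

We will also use that the nonzero vectors of a lattice with $0<(v,v)\le Q$ form finitely many orbits under an arithmetic group preserving the lattice \cite{BHC}. So, for fixed $A$ and $B$, the variations that are not $Q$-generic all map into a fixed finite union of special divisors.

\begin{proof}[Proof of Theorem \ref{C}]
Let $A,B$ be the rescalings of $\Lambda,\Lambda'$. Given a positive-dimensional subvariety not contained in $D$, take a log resolution $\pi:Y\to\bar X$, and write $\pi^*D=\sum n_iE_i$. This defines a variation. The monodromy around a component of $D$ is a transvection $\gamma\in\Gamma$, with $(\gamma-1)^2=0$. So $\gamma_i-1=n_i(\gamma-1)$ for such a $\gamma$, and we may take $\tau_i=n_i\tau$.

Choose $\lambda'$ with $\lambda/((n+1)\tau)<\lambda'<\sigma_n$. By Proposition \ref{slope}(1), $L-\lambda'\tau\,\pi^*D$ is pseudoeffective unless the subvariety lies in a fixed finite union of special divisors. Since $L$ is big, so is $(n+1)L-\lambda\pi^*D$.
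\end{proof}

Stirling's inequality gives
\[
\sigma_n\ge\frac e{2\pi}\cdot\frac n{2n+1}\exp\Bigl(-\frac{\log n+\frac12\log(2\pi(n+1))+\frac1{12(n+1)}}{n+1}\Bigr).
\]
The right side is increasing for $n\geq23$. At $n=23$, $59$ and $109$ it exceeds $0.1673$, $0.1907$ and $0.2002$ respectively. Therefore
\begin{equation}\label{numbers}
3\sigma_n>\tfrac12\ \ (n\ge23),\qquad\sqrt7\,\sigma_n>\tfrac12\ \ (n\ge59),\qquad\sigma_n>\tfrac15\ \ (n\ge109).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
(1) Call a variation with values in $\B^n$ and monodromy in $\Gamma$ \emph{exceptional} if $Y$ is not of general type or has a Zariski dense entire curve. Take a positive-dimensional subvariety not of general type, or the Zariski closure of a nonconstant entire curve. If it is not contained in $D$, a log resolution of it is an exceptional variation. So it suffices to show that, up to $\Gamma$, all exceptional variations take values in finitely many rational sub-balls of dimension at most $22$.

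We use induction on $n$. There is nothing to prove for $n\le22$, so let $n\ge23$. Take $\Lambda'=\ell^{-1}\Lambda$, so that $\tau=\ell\ge3$. Since $\Gamma$ is neat, each $\gamma_i$ is trivial or a transvection, and $\Delta=\sum_{\gamma_i\neq1}E_i$. By \eqref{numbers} and Proposition \ref{slope}(1), there is $Q$ such that every $Q$-generic variation has $L-\lambda\Delta$ pseudoeffective for some $\lambda>1/2$. Here $\kappa_m\ge2$, so by Proposition \ref{criterion} such a variation is not exceptional.

Thus, for an exceptional variation, $V_0$ contains a nonzero rational vector $v$ from a list that is finite modulo $\Gamma$. The monodromy acts on the definite rational space $V_0\cap V$ through a finite group, and hence trivially, by neatness. So the variation takes values in the ball of $V'=(Kv)^\perp$, and its monodromy lies in the stabilizer of $v$. This stabilizer is an arithmetic subgroup of $\U(V')$, and has level $\ell$ for the lattice $\Lambda\cap V'$. The induction hypothesis applies to each of the finitely many $v$.

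(2) Now call a variation exceptional if $m\ge4$ and $Y$ is not of general type. Run the same induction with $\tau=1$. For $n\ge109$ we have $\kappa_m\sigma_n>1$ by \eqref{numbers}, and the stabilizer of $v$ is again neat on $V'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The lattice $\Lambda=H_1(\mathcal A,\Z)$ defines a variation over the curve, with values in $\B^{g-1}$. The space $V_0\cap V$ is a proper sub-Hodge structure of $H_1$ at every point, so it is zero by simplicity. Hence the variation is $Q$-generic for every $Q$. In both parts the local monodromies are unipotent, and so $(\gamma_i-1)^2=0$.

In (1) we take $\Lambda'=\ell^{-1}\Lambda$ and $\tau_i=\ell$. If $g\ge24$, then \eqref{numbers} and Propositions \ref{slope}(1) and \ref{criterion}(1) show that the curve has genus at least $2$. This is a contradiction.

In (2), $\Lambda$ is self-dual for the hermitian form $h$. A nontrivial local monodromy satisfies $\gamma-1=t\sqrt{-\delta}\,h(\cdot,a)a$, with $t\in\Q$ and $a$ isotropic. Write $\Lambda\cap Ka=\mathfrak aa$. By self-duality, $h(\Lambda,a)=\bar{\mathfrak a}^{-1}$. So
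\[
(\gamma-1)\Lambda=t'\sqrt{-\delta}\,\mathfrak aa,\qquad t'=t/\operatorname{Nm}\mathfrak a\in\Q .
\]
As this lies in $\Lambda$, we have $t'\sqrt{-\delta}\in\mathcal O_K$. Since $\delta$ is squarefree, $t'\in\Z$. We may therefore take $\Lambda'=(\sqrt{-\delta})^{-1}\Lambda$, which is monodromy invariant, and $\tau_i=\sqrt\delta\ge\sqrt7$. If $g\ge60$ we reach the same contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take $Q$ as in the proof of Proposition \ref{slope}(2). Let $S$ be the union of the special divisors defined by the vectors of $A$, $A^\vee$, $B$ and $B^\vee$ with $0<(v,v)\le Q$. Let $Y'\subset X^*$ be a positive-dimensional subvariety that meets $X$ and is not contained in $S$. Let $\tilde Y$ be an irreducible component of its preimage in the symmetric domain. Define $V_0$ and $c$ from $\tilde Y$, using the Gaussian, so that $c<4.08$.

Suppose that some $\gamma\ne1$ in $\Gamma$ fixes $\tilde Y$ pointwise. Then $\gamma$ has finite order, and one of $M=\im(\gamma-1)$ and $M^\perp$ lies in $V_0$. The computation \eqref{theta}, with $\delta_\gamma\le2^r$, gives $c\ge2(\tau/2)^{1/2}>7$. This is impossible.

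So $Y'$ meets the locus where $\Gamma$ acts freely, and a log resolution of $Y'$ carries a $Q$-generic variation. Entire curves that are Zariski dense in $Y'$ lift to the resolution. Propositions \ref{slope}(2) and \ref{criterion} now give the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Let $\mathcal T$ be the transcendental lattice of the geometric generic fiber, with the sign of the form reversed. It has rank $d=22-\rho$ and defines a variation over the curve. By the Lefschetz theorem on $(1,1)$-classes, $V_0\cap V=0$. If the monodromy had root level $\tau>8\pi$, then Propositions \ref{slope}(2) and \ref{criterion}(1) would show that the curve has genus at least $2$. Hence every finite group $\Lambda'/\Lambda$ with trivial monodromy has order at most $(8\pi)^d$.

For the first statement, apply this to the finite subgroups of the invariants of $\Br(\mathcal S_{\bar k})\cong\mathcal T^\vee\otimes\Q/\Z$. For the second, apply it to $\mathcal T^\vee/\mathcal T$, which is equivariantly isomorphic to the discriminant group of $\NS(\mathcal S_{\bar k})$.
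\end{proof}

\end{document}
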